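\documentclass[11pt,letterpaper]{amsart}
\usepackage[left=3.18cm,right=3.18cm,top=3cm,bottom=3.1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\dif}{\,\textup{d}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\rs}{\mathfrak{r}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
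\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[$C^0$ generic regularity in all dimensions]{$C^0$ generic regularity for area minimizing hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a smooth Plateau boundary in $\R^{n+1}$, or a codimension one homology class in a closed oriented Riemannian $(n+1)$-manifold. For $n+1\leqslant11$, the area minimizers are known to become smooth after a small perturbation of the data. We prove that in every dimension they become smooth after a smooth conformal change of the metric which is arbitrarily small in $C^0\cap W^{1,p}$, for any $p<8$. Nothing is assumed about the tangent cones.
\end{abstract}
\maketitle

\section{Introduction}
Every smooth, closed, oriented submanifold $\Gamma^{n-1}\subset\R^{n+1}$ bounds an integral current of least area. Likewise, every class in $H_n(N;\mathbb{Z})$ of a closed oriented Riemannian manifold $(N^{n+1},g)$ contains one. These minimizers are smooth for $n\leqslant6$. For $n\geqslant7$ they can be singular along a set of dimension up to $n-7$; see \cite{BDGG,Sim}. Cheeger-Naber \cite{CN} and Naber-Valtorta \cite{NV} turned this bound into Minkowski estimates.

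It is conjectured that the singularities disappear after a small perturbation of the boundary or of the metric. This is due to Hardt-Simon \cite{HSb} and Smale \cite{Sma} for $n+1=8$, to Chodosh-Mantoulidis-Schulze \cite{CMSa} for $n+1=9,10$, and to Chodosh-Mantoulidis-Schulze-Wang \cite{CMSW} for $n+1=11$. In higher dimensions perturbations were only known to shrink the singular set. Its Hausdorff dimension can be brought below $n-9$ \cite{CMSb}, the same holds for its Minkowski dimension by X.~Li \cite{Li}, and \cite{CMSW} brings the Hausdorff dimension below $n-10$. These proofs move the minimizer in a monotone one-parameter family, which gains a bounded number of dimensions. As pointed out in \cite{CMSW}, from dimension 12 on one also has to face cones that are not known to be strictly stable, strictly minimizing or integrable. The recent all-dimensional dimension descents \cite{BW,BZ} keep the singular set and work around it.

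Here we remove the singular set in every dimension, at the price of measuring the perturbation in a weaker norm.

\begin{thm}\label{1}
Consider either a class in $H_n(N;\mathbb{Z})$, where $(N^{n+1},g)$ is closed and oriented, or the Plateau problem for a smooth, closed, oriented $\Gamma^{n-1}$ in $(N,g)=\R^{n+1}$. Given $\epsilon>0$ and $1\leqslant p<8$, there is a smooth positive function $\Psi$, equal to $1$ outside a compact set, with
\[\Vert\Psi-1\Vert_{C^0}+\Vert\nabla\Psi\Vert_{L^p}<\epsilon,\]
such that every minimizing integral current for the metric $\Psi^{2/n}g$ is supported on a smooth embedded hypersurface, with boundary contained in $\Gamma$ in the second case and without boundary in the first.
\end{thm}

The conjecture in its usual form asks for $C^\infty$-small perturbations. That remains open for $n+1\geqslant12$, and our argument does not give smallness in any H\"older norm. To our knowledge, however, no such statement was known in these dimensions even for the $C^0$ norm alone. Note that it is not enough to round off the singularities and lower the metric along the result. A minimizer for $\Psi^{2/n}g$ minimizes $g$-area up to a factor $1+O(\epsilon)$ \emph{at every scale}, including the scale of the rounding.

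We deduce Theorem \ref{1} from a local and quantitative statement. In it $\rs_E$ is the regularity scale of a set $E$; see Section \ref{S:prelim} for the definitions.

\begin{thm}\label{2}
Let $E_0$ minimize perimeter in an open subset $U$ of a Riemannian $(n+1)$-manifold. Suppose that $\sing E_0$ is compact, and let $W\Subset W'\Subset U$ be open neighborhoods of it. For every sufficiently small $\epsilon>0$ there is a set $E$ with $C^{1,\alpha}$ boundary, equal to $E_0$ outside $W$, such that
\begin{enumerate}[(1)]
\item $\Per(E)\leqslant\Per(F)+C(n)\epsilon\int_{E\Delta F}\max\{1,\rs_E^{-1}\}$ whenever $E\Delta F\Subset W'$;
\item $\rs_E\geqslant\exp(-C(n)\epsilon^{-2})$ on $W'$.
\end{enumerate}
Moreover, $E$ is $O(\epsilon)$-almost minimizing in $W'$, and $E\to E_0$ in $L^1$ as $\epsilon\to0$.
\end{thm}

The monotonicity formula bounds the total failure $D$ of a hypersurface to be conical about a point by a constant plus the work $I$ done by its mean curvature. At each of a sequence of scales we add to the perimeter a potential of relative size $\epsilon^2$. It forces a contribution $\epsilon^2$ to $D$ at \emph{every} point of small regularity scale, and it does much less work than that. After $C\epsilon^{-2}$ scales no such point can be left. The potential comes from the following result on linear equations over a cone. Here $V$ is a subspace of the spine, $y$ is the coordinate in $V$, and $r=\dist(\cdot,V)$.

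\begin{prop}\label{3}
Given a linear system on $\Omega$ (Definition \ref{system}) and $\delta\in(0,1)$, there are a compact set $K\subset\Omega\cap\{|y|\leqslant2,\ r\leqslant\delta\}$ and a function $\cP:L^1(K)\to[0,\delta]$ with
\[|\cP(u)-\cP(v)|\leqslant\int_Kr^{-1}|u-v|\]
and the following property. If $u$ is $1$-minimizing for $\cP$ in $\Omega\cap\{|y|<3,\ r<2\delta\}$, then for every center $(x,\tau)$,
\[|I(K)|\leqslant\delta\,(D(K)+1),\qquad\text{and}\qquad D(K)\geqslant2\ \text{ if }|x|\leqslant1.\]
\end{prop}

No condition is imposed on $u$ at the singular set of the cone, and this is why we need no information about the cone. The proof is an induction on $\dim V$. We first add a potential which is concave along one unstable direction, so that no minimizer can be both conical and $V$-invariant. This potential is local in $(y,r)$, so its work is an exact derivative for all centers at once. The points about which a minimizer is nearly conical must then lie near proper affine subspaces of $V$. Linearizing there gives a system of the same kind with a smaller spine. The unstable directions never run out, because the Morse index of the link exceeds the number of translations.

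Several ingredients have a history. The use of cone splitting to confine nearly conical points is from \cite{CN}, and was applied to families of minimizers in \cite{CMSa,Li}. Blowing up at a cylindrical cone goes back to Simon \cite{Simc}. Playing the Morse index against the number of free parameters is the idea of \cite{CM,MN}, and the index bound itself is classical; see \cite{Urb}. Monotonicity formulas with a homogeneous potential are due to Weiss \cite{Wei}, and concave potentials are known to rule out degenerate minimizers in the unstable obstacle problem \cite{MW}.

\subsection{Outline of the paper}
Section \ref{S:prelim} treats almost minimizers, the monotonicity formula and linear systems. We prove Proposition \ref{3} in Section \ref{SS:3}, Theorem \ref{2} in Section \ref{SS:2} and Theorem \ref{1} in Section \ref{SS:1}. The results quoted from the literature are stated in the Appendix.

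\section{Preliminaries}\label{S:prelim}
We assume $n\geqslant7$. The constants $c,C$ depend only on $n$ unless we say otherwise.

\subsection{Almost minimizers and the regularity scale}
\begin{defn}
A set $E$ is \emph{$\lambda$-almost minimizing} in $U$ if there is a bounded Borel function $\kappa\geqslant0$, with $\int_{B_s\cap U}\kappa\leqslant\lambda s^n$ for all balls $B_s$, such that
\begin{equation}\label{almost}
\Per(E)\leqslant\Per(F)+\int_{E\Delta F}\kappa\quad\text{whenever }E\Delta F\Subset U.
\end{equation}
\end{defn}
We use the following standard facts; see \cite{Mag}. For small $\lambda$ such sets are quasi-minimizers by Theorem \ref{MZ}, so they obey the usual density estimates. If $\lambda_i\to0$ and the metrics converge, then $\lambda_i$-almost minimizers subconverge to a minimizer, locally in $L^1$, as varifolds, and in the Hausdorff sense for the boundaries. The boundary $\p E$ has bounded mean curvature $h=\operatorname{div}\nu$, and $|h|\leqslant\kappa$ if $\kappa$ is upper semicontinuous.

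Fix $\eta=\eta(n)>0$ so that Allard's theorem applies to density ratios up to $1+2\eta$.
\begin{defn}
A ball $B_t$ is \emph{flat} if $\Per(E;B_t)\leqslant(1+\eta)\omega_nt^n$. The \emph{regularity scale} $\rs_E(z)$ is the supremum of all $s$ such that every ball $B_t(x)$ with $\dist(x,z)+t\leqslant s$ is flat.
\end{defn}
The function $\rs_E$ is $1$-Lipschitz. An almost minimizer has $C^{1,\alpha}$ boundary where $\rs_E>0$.

\begin{lem}\label{scale}
\begin{enumerate}[(1)]
\item Suppose that $\lambda_i$-almost minimizers $E_i$ converge to a minimizer $E$, with $\lambda_i\to0$. Then $\rs_{E_i}\to0$ on $\sing E$. On a compact set disjoint from $\sing E$, the $\rs_{E_i}$ have a positive lower bound for large $i$.
\item For $\gamma>0$ there are $\lambda,C>0$, depending on $n$ and $\gamma$, with the following property. If $E$ is $\lambda$-almost minimizing in $B_2$, for a metric $\lambda$-close to the Euclidean one in $C^2$, then for $s\leqslant1$ the set $\{\rs_E\leqslant s\}\cap B_1$ is covered by $Cs^{7-n-\gamma}$ balls of radius $s$.
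\end{enumerate}
\end{lem}
\begin{proof}
The first assertion follows from lower semicontinuity of the perimeter. By compactness and Allard's theorem there is $c>0$ such that, for small $\lambda$ and small scales $s$, the following holds. If $x\in\p E$ and $B_s(x)$ is flat, then so is every $B_t(x')$ with $\dist(x,x')\leqslant cs$ and $c^2s\leqslant t\leqslant cs$. Iterating at $x$, every ball of radius at most $cs$ containing $x$ is flat. Applied at all boundary points near a regular point of the limit, this gives the second assertion.

By Theorem \ref{CNthm} there is $\varsigma<1/4$ such that, for any minimizer in $B_2$, the singular points in $\bar B_1$ are covered by $\varsigma^{7-n-\gamma}$ open balls of radius $\varsigma$. By (1) and compactness the same holds for $\{\rs_E\leqslant s_0\}\cap\bar B_1$ if $\lambda$ and $s_0$ are small. Iterating down to the scale $s/s_0$ proves (2).
\end{proof}

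\subsection{The monotonicity formula}
Let $E$ be $\lambda$-almost minimizing with $\lambda$ small. For $x\in\p E$ put $d=\dist(\cdot,x)$ and $w=d\,\p_\nu d$. In $\R^{n+1}$ this is $w=(z-x)\cdot\nu$. Define
\begin{equation}\label{DI}
D(A)=\int_A w^2d^{-n-2},\qquad I(A)=\int_Ahw\,d^{-n},
\end{equation}
where we integrate over $A\cap\p E$. Test the first variation with $(\max\{d,s\}^{-n}-R^{-n})\,d\,\nabla d$ on $B_R(x)$ and let $s\to0$. For small $R$ this gives
\begin{equation}\label{mono}
D(B_R(x))\leqslant\frac1n|I(B_R(x))|+R^{1-n}\int_{B_R(x)\cap\p E}|h|+C.
\end{equation}
We will often use the Cauchy-Schwarz inequality
\begin{equation}\label{CS}
|I(A)|^2\leqslant D(A)\int_Ah^2d^{2-n}.
\end{equation}

\subsection{Linear systems}
Let $\bC\subset\R^{n+1}$ be a non-flat minimizing cone, and let $V$ be a subspace of its spine, of dimension $k\leqslant n-7$. Write points of $\reg\bC$ as $z=y+r\omega$, where $y\in V$, $r>0$ and $\omega\in\Lambda_V=\reg\bC\cap V^\perp\cap S^n$. The area element is $r^{n-k-1}\dif y\dif r\dif\omega$. Fixing $(y,r)$ gives a \emph{slice}, and $\langle\cdot,\cdot\rangle$ is the $L^2(\textup{d}\omega)$ product on it. A function or distribution $r^a\psi(\omega)$ is called \emph{$V$-conical of degree $a$}. For a subspace $V'\subset V$ the corresponding coordinates are $(y',r',\omega')$.

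\begin{defn}\label{system}
A \emph{linear system} with spine $V$ consists of $\bC$, $V$ and the following.
\begin{enumerate}[(a)]
\item A continuous $\rho\geqslant0$ on $\Lambda_V$ such that $\{\rho\geqslant t\}$ is compact for all $t>0$. We put $\Omega=\{z:\rho(\omega)>0\}$.
\item A symmetric operator $S$ on functions on $\{\rho>0\}\subset\Lambda_V$, which is bounded on $L^q$ for $1\leqslant q\leqslant\infty$ and commutes with multiplication by each $\one_{\{\rho>t\}}$. It acts on each slice, and we put $L=\Delta_{\bC}+|A_{\bC}|^2-r^{-2}S$.
\item A $V$-conical distribution $f=r^{-1}f_0(\omega)$ on $\Omega$.
\item A finite dimensional space $\cT$ of $C^1$ solutions of $L\tau=0$, $V$-conical of degree $0$.
\end{enumerate}
For a subspace $V'\subset V$, define a symmetric operator $J_{V'}$ on $\Omega\cap\Lambda_{V'}$ by $-L(r'\psi)=J_{V'}\psi/r'$. We require:
\begin{enumerate}[(e)]
\item For every $V'\subset V$, the operator $J_{V'}$ is negative definite on a subspace of $C_c^\infty(\Omega\cap\Lambda_{V'})$ of dimension greater than $\dim\cT+\dim V-\dim V'$.
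\end{enumerate}
\end{defn}

The \emph{force} of a $C^1$ function $u$ is $h=-Lu-f$. Put $Q(\phi)=-\int\phi L\phi$. We say that $u$ is \emph{$\kappa$-minimizing for $\cP$} in an open set if
\begin{equation}\label{linmin}
\int h\phi+\frac12Q(\phi)+\cP(u+\phi)-\cP(u)+\kappa\int|\phi|\geqslant0
\end{equation}
for all smooth $\phi$ compactly supported in that set. If $\cP$ is Lipschitz on $L^1$, this implies that $h$ is a bounded function there. A \emph{center} is a pair $(x,\tau)\in V\times\cT$. Given a center we put
\[w=u-(z-x)\cdot\nabla u+\tau,\qquad d=|z-x|,\]
and define $D$ and $I$ by \eqref{DI}, integrating over subsets of $\Omega$. The term $\tau$ records an infinitesimal displacement of $x$ off the spine.

\begin{lem}\label{index}
If $\Omega=\reg\bC$ and $S=0$, then $J_{V'}$ is negative definite on a subspace of $C_c^\infty(\Lambda_{V'})$ of dimension $n+2-\dim V'$.
\end{lem}
\begin{proof}
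Put $m=n-\dim V'$, so that $J_{V'}=-\Delta-|A|^2-(m-1)$. The coordinate functions of $V'^\perp$ have mean zero and Laplace eigenvalue $m-1$ on the link. So for $\psi=a+e\cdot\omega'$ with $e\in V'^\perp$, the quadratic form of $J_{V'}$ equals
\[-(m-1)a^2\Hau^{m-1}(\Lambda_{V'})-\int|A|^2\psi^2.\]
Since $\reg\bC$ is connected, analytic and not flat, this is negative unless $a=0$ and $e=0$. The singular set has zero capacity, so we can cut off this $(m+2)$-dimensional space and keep the form negative definite.
\end{proof}

\section{Proof of Results}
\subsection{Proof of Proposition \ref{3}}\label{SS:3}
Fix a linear system with $\dim V=k$, and a small $\delta_1>0$.

\smallskip
\noindent\textbf{The unstable potential.} By (e) with $V'=V$, there is a smooth compactly supported $\psi$ on $\Omega\cap\Lambda_V$, orthogonal to $\cT$, with $\langle\psi,J_V\psi\rangle=-1$. The function $\varphi=J_V\psi$ is bounded and compactly supported. It is also orthogonal to $\cT$, because $L\tau=0$ means $J_V\tau=-(n-k-1)\tau$. For a function $u$ on $\Omega$ put
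\[b_u(y,r)=r^{-1}\langle u,\varphi\rangle-\langle f_0,\psi\rangle.\]
Write $\varphi\otimes\varphi$ for the operator $v\mapsto\langle v,\varphi\rangle\varphi$ on each slice.

The system is invariant under rotations of $V$, so (e) amounts to finitely many conditions. We can therefore choose $t,c_0,\theta>0$ such that $\psi$ and $\varphi$ are supported in $\{\rho>2t\}$, and such that
\begin{equation}\label{room}
\begin{gathered}
\text{for each $V'\subset V$, the subspace in (e) can be taken supported in $\{\rho>2t,\ r>2c_0r'\}$,}\\
\text{with $J_{V'}+\theta r^{-2}\varphi\otimes\varphi$ negative definite on it.}
\end{gathered}
\end{equation}
Fix a nonzero test function $\phi_0=\zeta(y,r)\psi$, and choose $M>0$ with
\begin{equation}\label{unstable}
Q(\phi_0)<M\iint r^{-2}\langle\phi_0,\varphi\rangle^2\,r^{n-k-1}\dif y\dif r.
\end{equation}
Finally, choose $P\in C_c^\infty(\R)$ with
\begin{equation}\label{P}
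bP'(b)\leqslant0,\quad P''\leqslant\theta,\quad P''(0)=-M,\quad0\leqslant P\leqslant\delta_1,\quad|P'|\,\Vert\varphi\Vert_\infty\leqslant\tfrac12.
\end{equation}
To do so, take an even bump function with the first three properties, and replace it by $s^2P(b/s)$ with $s$ small. The \emph{modified system} is obtained by adding
\[\iint\big(P(b_{u+\phi})-P(b_u)\big)r^{n-k-1}\dif y\dif r\]
to the left side of \eqref{linmin}. Its force is
\begin{equation}\label{modified}
\tilde h=-Lu-f+r^{-1}P'(b_u)\varphi.
\end{equation}
It is invariant under translations along $V$ and under the rescalings $u\mapsto s^{-1}u(s\,\cdot)$.

\smallskip
\noindent\textbf{Potentials on a box.} The next lemma is needed twice: for the modified system, to carry out the induction, and for the perimeter, to prove Theorem \ref{2}. We treat both settings together. Let $0<\epsilon\leqslant\sigma<H$.
\begin{enumerate}
\item[(G)] The ball $B_7\subset\R^{n+1}$ carries a metric $\epsilon^3$-close to the Euclidean one in $C^3$. A \emph{state} $u$ is a $\sigma$-almost minimizing set in $B_7$, and its force $h$ is its mean curvature. A \emph{center} of $u$ is a point $x\in\p u$ with $\rs_u(x)\leqslant\sigma$. We put
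\[\cB=B_5,\qquad\cD_u=\cB\cap\{\rs_u>\sigma\},\qquad\cN_u=\cB\cap\{\sigma<\rs_u<H\}.\]
By $L^1(\cB)$ we mean the measurable subsets of $\cB$, with $\Vert u-v\Vert_A=|(u\Delta v)\cap A|$. A state is \emph{$\kappa$-minimizing for $\cP$} in $\cN_u$ if $\Per(u)+\cP(u)\leqslant\Per(v)+\cP(v)+\kappa|u\Delta v|$ whenever $u\Delta v\Subset\cN_u$.
\item[(L)] A \emph{state} is an integrable $C^1$ function $u$ on
\[\cB=\cD_u=\cN_u=\{|y|<5,\ \sigma<r<H,\ \rho>t\}.\]
Minimality and the force $h$, and hence $I$, refer to the modified system. The centers are all pairs $(x,\tau)\in V\times\cT$, and $\Vert\cdot\Vert_A$ is the $L^1(A)$ norm.
\end{enumerate}

\begin{lem}\label{box}
Let $\delta,H\in(0,1/4]$. Assume Proposition \ref{3} for all linear systems in setting (G), and for those with spine of dimension less than $k$ in setting (L). Then there is $\sigma\in(0,H)$, independent of the metric in (G), with the following property. For every $\epsilon\leqslant\sigma$ there are a function $\cQ:L^1(\cB)\to[0,\delta\epsilon^2]$ and compact sets $K_u\subset\cB\cap B_3$, for $u\in L^1(\cB)$, such that:
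\begin{enumerate}[(1)]
\item $\cQ(v)\leqslant\cQ(u)+2\delta\epsilon\Vert u-v\Vert_{\cB}+\sigma^{-1}\epsilon\Vert u-v\Vert_{K_u}$ for all $u,v$.
\item If $u$ is a state, then $K_u\subset\cN_u$. In (G), if also $\cQ(u)<\delta\epsilon^2$, then $\rs_u(0)\leqslant2$.
\item If a state $u$ is $\frac\epsilon2$-minimizing for $\cQ$ in $\cN_u$, then $\int_{K_u}h^2\leqslant\delta^2\epsilon^2$, and its centers satisfy
\[|I(K_u)|\leqslant\delta\big(D(\cD_u)+\epsilon^2\big)\ \text{ if }|x|\leqslant4,\qquad D(\cD_u)\geqslant\epsilon^2\ \text{ if }|x|\leqslant1.\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: Reduction to one reference.} Call $R\in L^1(\cB)$ \emph{good} if there are a compact $K\subset\cB\cap B_3$ and a $\sigma^{-1}\epsilon$-Lipschitz function $\cP_R:L^1(K)\to[0,\delta\epsilon^2]$ as follows. Every state $u$ with $\Vert u-R\Vert_{\cB}\leqslant3\epsilon$ has $K\subset\cN_u$. If it is moreover $\epsilon$-minimizing for $\cP_R$ in $\cN_u$, it satisfies the conclusions of (3) with $K_u=K$. When no state within $3\epsilon$ of $R$ has a center with $|x|\leqslant1$, the reference $R$ is good with $K=\emptyset$ and $\cP_R\equiv\delta\epsilon^2$, and we make this choice.

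Suppose that every $R$ is good. Take a dense sequence $R_l$ in $L^1(\cB)$ and put
\begin{gather*}
\pi_l(u)=\max\Big\{0,\ \Vert u-R_l\Vert_{\cB}-2\epsilon,\ \max_{j<l}\big(2\epsilon-\Vert u-R_j\Vert_{\cB}\big)\Big\},\\
\cQ=\inf_l\big(2\delta\epsilon\,\pi_l+\cP_{R_l}\big).
\end{gather*}
For each $u$ we have $\pi_l(u)=0$ for the first $l$ with $\Vert u-R_l\Vert_{\cB}\leqslant2\epsilon$, and $\pi_l(u)\geqslant\epsilon$ for all large $l$. So $\cQ(u)\leqslant\delta\epsilon^2$, and the infimum is attained at some $l$ with $\Vert u-R_l\Vert_{\cB}\leqslant3\epsilon$. Let $K_u$ be the compact set of this $R_l$. As $\pi_l$ is $1$-Lipschitz,
\[\cQ(v)-\cQ(u)\leqslant2\delta\epsilon\Vert u-v\Vert_{\cB}+\cP_{R_l}(v)-\cP_{R_l}(u).\]
This gives (1), (3) and the first part of (2). In (G), if $\cQ(u)<\delta\epsilon^2$, then $u$ is within $6\epsilon$ of a state having a center with $|x|\leqslant1$. By Lemma \ref{scale}(1) and compactness, $\rs_u(0)\leqslant2$ once $\sigma$ is small.

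It remains to show that every $R$ is good when $\sigma$ is small. Suppose instead that $\epsilon_i\leqslant\sigma_i\to0$ and that $R_i$ is not good. We pass to subsequences freely.

\smallskip
\emph{Step 2: The limiting spine.} A \emph{candidate} is a sequence of states $u_i$, with centers satisfying $|x_i|\leqslant4$, such that
\[\Vert u_i-R_i\Vert_{\cB}\leqslant3\epsilon_i,\qquad D(\cD_{u_i})=O(\epsilon_i^2),\qquad\sup_{\cN_{u_i}}|h_i|=O(\epsilon_i).\]
The choice $K=\emptyset$, $\cP_{R_i}=0$ fails. So there is a candidate $u_i^0$ with $|x_i^0|\leqslant1$ which is $\epsilon_i$-minimizing for the zero potential. Choose a subsequence admitting as many candidates $u_i^0,\dots,u_i^j$ as possible whose limit points $x^a=\lim x_i^a$ are affinely independent. Let $V'$ be their affine span. By maximality, the limit point of any candidate, along any further subsequence, lies in $V'$.

After rigid motions tending to the identity, which in (L) are motions of $V$, we may assume $x_i^a\in V'$. We center the coordinates $(y',r',\omega')$ at the point of $V'$ nearest to the origin. Points of $V'$ with $|x|\leqslant1$ then have $|y'|\leqslant1$.

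In (L), let $s_i=\sum_a\ell_i^a(y)\tau_i^a$, where the $\ell_i^a$ are affine and $\ell_i^a(x_i^{a'})=\delta_{aa'}$. Then $Ls_i=0$. Adding $s_i$ to a state leaves $b_u$ unchanged and adds $s_i(x,\cdot)\in\cT$ to $w$. So, after adding $s_i$ to $R_i$ and to all states, we may assume $\tau_i^a=0$ for all $a$. Put $\Omega'=\{\rho>t,\ r>c_0r'\}$.

In (G), all candidates converge in $B_5$ to the same minimizer. By Lemma \ref{scale}(1), it is singular at $x^0$ and has $(z-x^a)\cdot\nu=0$ on its regular part for each $a$. Hence it is a non-flat minimizing cone $\bC$ whose spine contains $V'$. Put $\Omega'=\reg\bC$.

In both settings let $\cO=\Omega'\cap\{|y'|<3,\ r'<H/2\}$. Each compact subset of $\cO$ lies in $\cN_{u_i}$ for large $i$. In (G), Allard's theorem shows that a candidate is a normal graph over such a set, of a function tending to $0$ in $C^{1,\alpha}$. We denote this function by $u_i$ too. From now on, all estimates are meant on compact subsets of $\cO$.

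\smallskip
\emph{Step 3: Conical approximation.} The difference of two functions with forces $O(\epsilon_i)$ solves a uniformly elliptic linear equation with right side $O(\epsilon_i)$. In (G) its coefficients are uniformly $C^\alpha$, and the metric contributes errors $O(\epsilon_i^3)$ in divergence form. In (L) the operator is $\Delta$ plus a term which is bounded on every $L^q$ and commutes with $\one_{\{\rho>t'\}}$ for $t<t'<2t$. By interior estimates,
\begin{equation}\label{interior}
\text{if such a difference is $O(\epsilon_i)$ in $L^1$, then it is $O(\epsilon_i)$ in $C^{1,\alpha}$.}
\end{equation}

Let $\mathcal{G}$ be the group of maps $\gamma(z)=sz+v$ with $s>0$ and $v\in V'$. It acts simply transitively on the pairs $(y',r')$, and acts on functions by $u^\gamma=s^{-1}u\circ\gamma$. The function $w$ is the velocity of dilation about the center. So the bound on $D$ shows that a small dilation about $x_i^a$ changes $u_i^a$ by $O(\epsilon_i)$ in $L^1$. Since $u_i^a-u_i^0=O(\epsilon_i)$ in $L^1$, it changes $u_i^0$ by as little. Products of $j+1$ such dilations fill a fixed neighborhood of the identity in $\mathcal{G}$. Composing these and using \eqref{interior}, we get $(u_i^0)^\gamma-u_i^0=O(\epsilon_i)$ in $C^{1,\alpha}$, locally uniformly in $\gamma$, wherever both terms are defined in $\cO$.

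Let $\bar u_i$ be the $V'$-conical function of degree $1$ obtained by averaging $u_i^0/r'$ against a fixed smooth probability density in $(y',r')$. Then $u_i^0-\bar u_i$ is an integral of the differences $u_i^0-(u_i^0)^\gamma$ against a smooth kernel. With \eqref{interior} again, every candidate satisfies
\begin{equation}\label{close}
u_i-\bar u_i=O(\epsilon_i)\quad\text{in }C^{1,\alpha}.
\end{equation}

\smallskip
\emph{Step 4: In setting (L), $V'\neq V$.} Suppose $V'=V$. Then $\bar b_i=b_{\bar u_i}$ is a constant, and $\langle-L\bar u_i-f,\psi\rangle=\bar b_i/r$. Test \eqref{modified} for $u_i^0$ against $\zeta(y,r)\psi$, with $\zeta\geqslant0$. Using \eqref{close} and $\langle\varphi,\psi\rangle=-1$, we find
\[\bar b_i-P'(\bar b_i)=O(\epsilon_i).\]
Since $bP'(b)\leqslant0$, it follows that $\bar b_i\to0$. So $b_{u_i^0}\to0$, and the minimality of $u_i^0$ gives in the limit
\[\frac12Q(\phi)+\iint\Big(P\big(r^{-1}\langle\phi,\varphi\rangle\big)-P(0)\Big)r^{n-k-1}\dif y\dif r\geqslant0\]
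for all $\phi\in C_c^\infty(\cO)$. Take for $\phi$ a small multiple of a rescaled copy of $\phi_0$. As $P'(0)=0$ and $P''(0)=-M$, this contradicts \eqref{unstable}.

\smallskip
\emph{Step 5: The limiting linear system.} We construct a linear system on $\Omega'$ with spine $V'$. In (G), let $S'=0$ and $\rho'=\min\{1,\dist(\cdot,\sing\bC)\}$. In (L), the functions $P''(b_{\bar u_i})$ converge weakly-$*$ to a bounded function $\beta\leqslant\theta$, which is $V'$-conical of degree $0$ and constant on $V$-slices. Put
\[S'=(r'/r)^2(S+\beta\,\varphi\otimes\varphi),\qquad\rho'=\min\{t,\ (\rho-t)_+,\ (r/r'-c_0)_+\}.\]
Conditions (a) and (b) of Definition \ref{system} hold, because $\varphi$ is supported in $\{\rho>2t\}$. Let $L'$ and $Q'$ be the resulting operator and form.

By \eqref{close}, for each candidate $(u_i-\bar u_i)/\epsilon_i$ subconverges in $C^1$ to some $v$, and $h_i/\epsilon_i$ subconverges weakly-$*$ to some $h$. Subtracting the equations of two candidates gives $-L'(v-v')=h-h'$. So $f'=-L'v-h$ does not depend on the candidate. The same subtraction applies to $u_i$ and $u_i^\gamma$, and $\bar u_i^\gamma=\bar u_i$. Therefore $f'$ is $V'$-conical of degree $-1$, which is (c).

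Next consider translations normal to $V'$. In (G) these are the vectors $a=e\in V'^\perp$, and $u^{a}$ is the graph function of the set translated by $-e$. In (L) they are the pairs $a=(e,\tau)$ with $e\in V\cap V'^\perp$ and $\tau\in\cT$, and $u^a=u(\cdot+e)+\tau$. Let $\p_au=\frac{\textup{d}}{\textup{d}s}u^{sa}|_{s=0}$. It is linear in $a$, and
\begin{equation}\label{lip}
|\p_au-\p_au'|\leqslant C|e|\,\Vert u-u'\Vert_{C^1},
\end{equation}
with $C$ depending on the compact set. For the center obtained by displacing $x\in V'$ by $a$, we have
\begin{equation}\label{w}
w=u-(z-x)\cdot\nabla u+\p_au.
\end{equation}
In (G) this holds up to a factor $1+o(1)$ and an error $O(\epsilon_i^3)$.

Suppose that $e_i\to0$ and $\p_{a_i}u_i^0=O(\epsilon_i)$ in $L^1$. Then $(u_i^0)^{sa_i}-u_i^0=O(\epsilon_i)$ uniformly for $0\leqslant s\leqslant1$, first in $L^1$ and then in $C^{1,\alpha}$ by \eqref{interior}. By \eqref{lip} and \eqref{close}, the three functions
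\[(u_i^0)^{a_i}-u_i^0,\qquad\p_{a_i}u_i^0,\qquad\p_{a_i}\bar u_i\]
differ uniformly by $o(\epsilon_i)$. Divided by $\epsilon_i$, they subconverge to one $C^1$ function $\tau'$. The first expression shows $L'\tau'=0$, since translating by $e_i\to0$ does not change the weak limit of $h_i/\epsilon_i$. The third shows that $\tau'$ is $V'$-conical of degree $0$.

Choose a subsequence admitting as many linearly independent limits $\tau'$ as possible, and let $\cT'$ be their span. Any such limit along a further subsequence lies in $\cT'$. Since $\p_a$ is linear in $a$,
\[\dim\cT'\leqslant n+1-\dim V'\ \text{ in (G)},\qquad\dim\cT'\leqslant\dim\cT+k-\dim V'\ \text{ in (L)}.\]
Condition (e) now follows from Lemma \ref{index} in (G), and from \eqref{room} and $\beta\leqslant\theta$ in (L).

\smallskip
\emph{Step 6: Conclusion.} By Step 4 and our hypothesis, Proposition \ref{3} holds for this system. Apply it with a constant $\delta'$ much smaller than $\delta$ and $H$, to get $K'$ and $\cP'$. Define
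\[\cP_{R_i}(u)=\epsilon_i^2\,\cP'\big((u-\bar u_i)/\epsilon_i\big).\]
In (L) we take $K=K'$. In (G) we take $K=\{z+s\nu_{\bC}(z):z\in K',\ |s|\leqslant s_0\}$, with $s_0$ small and fixed. In this formula a set $u$ then stands for the function $\int_{-s_0}^{s_0}\one_u(z+s\nu_{\bC})\dif s-s_0$ on $K'$, which for a small graph is its graph function.

For large $i$, the function $\cP_{R_i}$ has the required range and Lipschitz constant, and $K\subset\cN_u\cap B_3$ for all states $u$ within $3\epsilon_i$ of $R_i$. If such a state is $\epsilon_i$-minimizing for $\cP_{R_i}$, then $|h|\leqslant\epsilon_i(1+2\cdot\one_K/r')$ on $\cN_u$. Hence $\int_Kh^2\leqslant\delta^2\epsilon_i^2$, as $r'^{-2}$ is integrable on the cone and $\delta'$ is small.

Since $R_i$ is not good, there is such a minimizing state $u_i$ with a center that violates one of the two displayed inequalities in (3). In either case $D(\cD_{u_i})=O(\epsilon_i^2)$; for the first inequality this follows from \eqref{CS} and $|h_i|=O(\epsilon_i)$. So $u_i$ is a candidate, and $x_i\to x\in V'$. Its center is therefore obtained by displacing a point of $V'$ by some $a_i$ with $e_i\to0$. By \eqref{close} and \eqref{w}, $\p_{a_i}u_i=O(\epsilon_i)$ in $L^2$. By \eqref{lip} and Step 5, $\p_{a_i}u_i/\epsilon_i$ converges uniformly to some $\tau'\in\cT'$.

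Let $v$ be the limit of $(u_i-\bar u_i)/\epsilon_i$. Then $w_i/\epsilon_i$ converges uniformly on $K'$ to the function $w$ of $v$ for the center $(x,\tau')$, and $h_i/\epsilon_i$ converges weakly-$*$ to $-L'v-f'$. So $\epsilon_i^{-2}D(K)$ and $\epsilon_i^{-2}I(K)$ converge to the quantities $D(K')$ and $I(K')$ of $v$.

Finally, compare $u_i$ with $u_i+\epsilon_i\phi$ for $\phi\in C_c^\infty(\cO)$. The perimeter, or the energy of the modified system, changes by
\[\epsilon_i^2\Big(\int\epsilon_i^{-1}h_i\phi+\frac12Q'(\phi)+o(1)\Big).\]
Hence $v$ is $1$-minimizing for $\cP'$ in $\cO$. Proposition \ref{3} now shows that both inequalities in (3) hold for large $i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{3}]
We use induction on $k$. The hypothesis of Lemma \ref{box} in setting (L) is the inductive hypothesis, and is empty for $k=0$.

Take a lattice in $V$ that comes within distance $1$ of every point. Color it with a bounded number of colors so that points of the same color are at least $10$ apart. Apply Lemma \ref{box} with $\delta_1$ once for each color: first with $H=1/4$, and each later time with $H$ equal to the previous $\sigma$. Let $\sigma$ denote the last value. Take $\epsilon\leqslant\delta_1\sigma/4$, and put
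\[\ell=\lceil2\epsilon^{-2}\rceil,\qquad r_j=\epsilon\sigma^j\quad(1\leqslant j\leqslant\ell).\]
For each $j$, and each point $a$ of the lattice scaled by $r_j$ with $|a|\leqslant3/2$, put $r_a=r_j$ and $u^{(a)}=r_a^{-1}u(a+r_a\,\cdot)$. Let $\cQ_a$ be the function belonging to the color of $a$, and let $\cB_a$ be the corresponding box, scaled by $r_a$ and moved to $a$. Pairs $(j,a)$ with different $j$ are regarded as distinct. These boxes are pairwise disjoint. With $\mathcal{W}=\{(y,r):|y|\leqslant2,\ \sigma r_\ell\leqslant r\leqslant\epsilon\}$, they lie in $K=\mathcal{W}\times\{\rho\geqslant t\}$. Define
\[\cP(u)=\iint_{\mathcal{W}}P(b_u)\,r^{n-k-1}\dif y\dif r+\sum_ar_a^n\,\cQ_a(u^{(a)}).\]
Then $0\leqslant\cP\leqslant C\delta_1$. The Lipschitz bound follows from \eqref{P} and Lemma \ref{box}(1).

Let $u$ be $1$-minimizing for $\cP$, and fix a center $(x,\tau)$. Since $r_a\leqslant\epsilon/2$, each $u^{(a)}$ satisfies the hypothesis of Lemma \ref{box}(3). Let $K_a\subset\cB_a$ be its compact set. Note that $D$ and $I$ are scale invariant. If $|x|\leqslant1$, then for each $j$ some $a$ has $|x-a|\leqslant r_j$. Hence $D(K)\geqslant\ell\epsilon^2\geqslant2$.

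To estimate $I(K)$, write $h=\tilde h-r^{-1}P'(b_u)\varphi$ on $K$. Let $X=(y-x)\cdot\nabla_y+r\p_r$. Since $\varphi$ is orthogonal to $\tau$, we have $\langle w,\varphi\rangle=-rXb_u$. So the second term of $h$ contributes
\[\iint_{\mathcal{W}}X\big(P(b_u)\big)\,d^{-n}r^{n-k-1}\dif y\dif r\]
to $I(K)$. In polar coordinates about $(x,0)$, the integrand is an exact derivative along each ray, times a bounded function of the direction. As $\mathcal{W}$ is convex, this contribution has absolute value at most $C\delta_1$.

Let $\tilde I$ be the contribution of $\tilde h$. Let $K^*$ be the union of the $K_a$ with $|x-a|\leqslant4r_a$; there are at most $C$ of these for each $j$. By Lemma \ref{box}(3),
\begin{equation}\label{near}
|\tilde I(K^*)|\leqslant C\delta_1\big(D(K)+\ell\epsilon^2\big).
\end{equation}
Off the sets $K_a$ we have $|\tilde h|\leqslant1+\sum_a2\delta_1\epsilon r_a^{-1}\one_{\cB_a}$, by Lemma \ref{box}(1). On the $K_a$ not in $K^*$ we have $d\geqslant|x-a|/4$, and we use the $L^2$ bound in Lemma \ref{box}(3). This gives
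\begin{equation}\label{far}
\int_{K\setminus K^*}\tilde h^2d^{2-n}\leqslant C\epsilon^2+C\delta_1^2\epsilon^2\sum_a\Big(1+\frac{|x-a|}{r_a}\Big)^{2-n}\leqslant C\epsilon^2+C\delta_1^2\ell\epsilon^2,
\end{equation}
where the sum at each scale is bounded because $k<n-2$. Together with \eqref{CS}, these estimates give $|I(K)|\leqslant C\delta_1(D(K)+1)$. As $C$ depends only on $n$, it suffices to take $\delta_1=\delta/C$.
\end{proof}

\subsection{Proof of Theorem \ref{2}}\label{SS:2}
\begin{proof}
Fix an open set $W_1$ with $\sing E_0\subset W_1\Subset W$, and a small $\delta=\delta(n)$. Any maximal $s$-separated subset of $W_1$, with $s$ small, can be colored with $C(n)$ colors so that points of the same color are at least $11s$ apart. As before, apply Lemma \ref{box}, now in setting (G), once for each color, with $H$ equal to $1/4$ or to the previous $\sigma$. The last value $\sigma$ depends only on $n$. Put
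\[\ell=\lceil C_0\epsilon^{-2}\rceil,\qquad r_j=\epsilon^n(\delta\sigma)^j\quad(1\leqslant j\leqslant\ell),\]
where $C_0=C_0(n)$ is chosen at the end. For each $j$ take a colored maximal $r_j$-separated set of points $a\in W_1$, and put $r_a=r_j$. In normal coordinates at $a$ rescaled by $r_a$, the metric is as in (G) if $\epsilon$ is small. Write $F^{(a)}$ for a set $F$ in these coordinates, and $\cB_a=B_{5r_a}(a)$. Let $E$ minimize
\[\Per(F)+\epsilon|F\Delta E_0|+\sum_ar_a^n\,\cQ_a(F^{(a)})\]
among the sets equal to $E_0$ outside $W'$. It exists because the $\cQ_a$ are continuous in $L^1$.

Call $a$ \emph{active} if $\cQ_a(E^{(a)})<\delta\epsilon^2$. The other terms are at their maximum, so they cannot increase when $E$ is varied. By Lemma \ref{box}(1), $E$ satisfies \eqref{almost} in $W'$ with
\begin{equation}\label{kappa}
\kappa=\epsilon+\sum_{a\text{ active}}\frac{\epsilon}{r_a}\big(2\delta\,\one_{\bar\cB_a}+\sigma^{-1}\one_{K_a}\big).
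\end{equation}

\smallskip
\emph{Step 1: $E$ is almost minimizing.} Let $m(s)=\sup_xs^{-n}\int_{B_s(x)}\kappa$. We claim that $m(s)\leqslant C_1\epsilon$ for all $s$ below a fixed small radius $R$, with $C_1=C_1(n)$. This is clear for $s\leqslant r_\ell$. Suppose that it holds up to some $s$. By covering, $m\leqslant CC_1\epsilon$ up to $100s$. So for small $\epsilon$, the set $E$ is a state in every box with $r_a\leqslant2s$, and Lemma \ref{scale}(2) with $\gamma=1$ applies at scales up to $20s$.

Let $s'\leqslant2s$. By Lemma \ref{box}(2), active points with $r_a\leqslant s'$ have $\rs_E(a)\leqslant2r_a$. So at most $C(s'/r_j)^{n-6}$ active boxes of scale $r_j\leqslant s'$ meet a ball of radius $s'$. They contribute at most $C\epsilon(r_j/s')^6$ to $m(s')$. The boxes of scale $r_j>s'$ contribute at most $C\epsilon s'/r_j$. Summing over $j$ gives $m(s')\leqslant C\epsilon$ with $C$ independent of $C_1$. This proves the claim.

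Thus $E$ is $O(\epsilon)$-almost minimizing, and every active box lies in $\{\rs_E\leqslant7r_a\}$. Summing \eqref{kappa} over the scales gives $\kappa\leqslant C\epsilon\max\{1,\rs_E^{-1}\}$, which is (1).

\smallskip
\emph{Step 2: $E=E_0$ outside $W$.} In this step constants may depend on the data. Compare $E$ with $E_0$ and use $\Per(E_0)\leqslant\Per(E)$. This gives
\[\epsilon|E\Delta E_0|\leqslant\sum_{a\text{ active}}\delta\epsilon^2r_a^n\leqslant C\epsilon^{6n+2}.\]
In particular $E\to E_0$. There are no boxes near $\p W$. So there $\p E$ is a graph over $\p E_0$ of a function $u$ tending to $0$ in $C^{1,\alpha}$, and the volume bound gives $\sup|u|=o(\epsilon)$. Where $u\neq0$, its mean curvature is $-\epsilon\operatorname{sign}u$. Hence $a^{ij}\nabla_{ij}|u|+b^i\nabla_i|u|\geqslant\epsilon/2$ on $\{u\neq0\}$, for uniformly elliptic and bounded coefficients. By the maximum principle, $u(z)\neq0$ would imply $\sup_{B_s(z)}|u|\geqslant c\epsilon s^2$ for a fixed small $s$. So $E=E_0$ near $\p W$. Since $E_0$ is minimizing, replacing $E$ by $E_0$ outside $W$ would strictly decrease the functional unless they already agree there.

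\smallskip
\emph{Step 3: The regularity scale.} Suppose that $x\in\p E\cap\overline{W'}$ has $\rs_E(x)\leqslant\sigma r_\ell$. By Lemma \ref{scale}(1), $x\in W_1$ when $\epsilon$ is small, and $x$ is a center for every box near it.

Each $E^{(a)}$ is $\frac\epsilon2$-minimizing for $\cQ_a$ in its set $\cN$. To see this, consider the other terms of \eqref{kappa}, rescaled by $r_a$.
\begin{itemize}
\item Active boxes of smaller scale lie in $\{\rs_E\leqslant7\delta\sigma r_a\}$, so they miss $\cN$.
\item The other sets $K_{a'}$ of the same scale miss $\cN$. They lie in disjoint boxes if the color is the same, and in disjoint ranges of $\rs_E$ otherwise.
\item All remaining terms add up to at most $C\delta\epsilon\leqslant\epsilon/2$.
\end{itemize}

So Lemma \ref{box}(3) applies to every box. If $\dist(x,a)\leqslant4r_a$, then the set $\cD$ of $a$ lies in $\{\sigma r_a<\rs_E\leqslant10r_a\}$. These ranges are disjoint for different scales. Writing $D=D(B_R(x))$, we obtain
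\[D\geqslant\ell\epsilon^2.\]
We estimate $I(B_R(x))$ as in \eqref{near} and \eqref{far}, using $|h|\leqslant\kappa$ off the sets $K_a$. Only active $a$ occur in the sum in \eqref{far}. By Lemma \ref{scale}(2), at most $Cq^{n-6}$ of those of scale $r_j$ lie within distance $qr_j\leqslant2R$ of $x$, for $q\geqslant1$. So the sum at each scale is again at most $C$. With \eqref{CS} we get
\[|I(B_R(x))|\leqslant C\delta(D+\ell\epsilon^2)+C\epsilon\sqrt D\leqslant\tfrac12D+1,\]
if $\delta=\delta(n)$ and $\epsilon$ are small. The bound on $\kappa$ and Lemma \ref{scale}(2) also give $R^{1-n}\int_{B_R(x)\cap\p E}|h|\leqslant C$. Now \eqref{mono} yields $C_0\leqslant D\leqslant C$, with $C$ independent of $C_0$. This is false for large $C_0$.

Hence $\rs_E>\sigma r_\ell$ on $\p E\cap\overline{W'}$. This proves (2), and shows that $\p E$ is $C^{1,\alpha}$.
\end{proof}

\subsection{Proof of Theorem \ref{1}}\label{SS:1}
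\begin{proof}
Let $T$ be a minimizer and $\Sigma=\spt T$. By Theorem \ref{structure}, $\sing T$ is a compact set disjoint from $\Gamma$. It has a neighborhood $U$ in which $\Sigma=\p E_0$ for a minimizing set $E_0$, such that the regular part of $\Sigma$ is connected in each component of $U$. Choose small neighborhoods $W\Subset W''\Subset W'\Subset U$ of $\sing T$. Let $E_i$ be given by Theorem \ref{2} for a sequence $\epsilon_i\to0$. Constants may now depend on the data and on $p$, but not on $i$ or on the parameter $\theta$ below.

\smallskip
\emph{Step 1: Smoothing.} For $E_i\Delta F\Subset W'$ put $A_1=\Hau^n(\p E_i\setminus\p^*F)$ and $A_2=\Hau^n(\p^*F\setminus\p E_i)$. Then $\Per(E_i)-\Per(F)=A_1-A_2$ and $\Per(E_i\Delta F)=A_1+A_2$. So almost minimality and Theorem \ref{MZ} give $A_1\leqslant(1+o(1))A_2$, that is,
\begin{equation}\label{quasi}
\Per(E_i)\leqslant\Per(F)+o(1)\,\Hau^n(\p^*F\setminus\p E_i).
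\end{equation}

Let $\tilde r_i$ be a smooth positive function on $N$ which is comparable to $\min\{\rs_{E_i},1\}$ in $W'$, is constant outside $W'$, and satisfies $|\nabla^l\tilde r_i|\leqslant C_l\tilde r_i^{1-l}$. By Theorem \ref{2}(1) and Allard's theorem, at the scale $\tilde r_i$ the hypersurface $\p E_i$ is everywhere $o(1)$-close in $C^1$ to a smooth minimal graph with uniform estimates. Mollify it at the scale $\vartheta_i\tilde r_i$, where $\vartheta_i\to0$ sufficiently slowly, and cut off the change between $W$ and $W''$. This moves $E_i$ by a diffeomorphism supported in $W''$ with bi-Lipschitz constant $1+o(1)$, so \eqref{quasi} persists. We keep the name $E_i$.

Replacing $\p E_0$ by $\p E_i$ in $\Sigma$ now gives a smooth compact hypersurface $\Sigma_i$, with $|A|\leqslant C/\tilde r_i$, $|\nabla A|\leqslant C/\tilde r_i^2$ and normal injectivity radius at least $c\tilde r_i$. Extend $\Sigma$ and $\Sigma_i$ across their boundary by a fixed thin collar, to compact sets $\hat\Sigma$ and $\hat\Sigma_i$. By the constancy theorem, a competitor supported in $\hat\Sigma$ or $\hat\Sigma_i$ vanishes on the collar.

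\smallskip
\emph{Step 2: A discontinuous weight.} Fix a small $\theta>0$. For a competitor $T'$ put
\[\bM_i(T')=\bM(T')+\theta\Vert T'\Vert(N\setminus\hat\Sigma_i).\]
This is lower semicontinuous, so it has a minimizer $T_i$; in $\R^{n+1}$, radial projection confines the problem to a fixed ball. We claim that $T_i$ is supported in $\Sigma_i$ for all large $i$ in a subsequence.

A competitor $T'$ supported in $\Sigma$ equals $m\,\p[\![E_0]\!]$ in $U$, with $m$ locally constant. Let $T'^{(i)}$ be the competitor obtained by replacing $E_0$ with $E_i$. Then $T'^{(i)}\to T'$, and the masses converge by \eqref{quasi}. Comparing $T_i$ with $T^{(i)}$, we see that a subsequence of the $T_i$ converges to a mass minimizer $T'$ supported in $\Sigma$. Write $T_i=T'^{(i)}+\p f_i$, where the $f_i$ are integer valued and tend to $0$ in $L^1$. With $\mu_i=\Vert T_i\Vert(N\setminus\hat\Sigma_i)$, minimality gives
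\begin{equation}\label{gain}
\bM(T_i)+\theta\mu_i\leqslant\bM(T'^{(i)}).
\end{equation}

Take a compact shell $Y\subset W'\setminus\overline{W''}$ separating $W''$ from $\p W'$. Near $Y$, the hypersurface $\Sigma_i=\Sigma$ is smooth and fixed, and the variation of $f_i$ off $\Sigma$ is at most $\mu_i$. Apply the relative isoperimetric inequality on each side of $\Sigma$, in finitely many small balls covering $Y$. Since $f_i\to0$ is integer valued, this gives $\int_Y|f_i|=o(1)\mu_i$. By slicing, there is a domain $Z$ with $W''\Subset Z\Subset W'$ such that $f_i^1=f_i\one_Z$ and $f_i^2=f_i-f_i^1$ satisfy
\[\bM(T'^{(i)}+\p f_i^1)+\bM(T'^{(i)}+\p f_i^2)\leqslant\bM(T_i)+\bM(T'^{(i)})+o(1)\mu_i.\]
The second term on the left is at least $\bM(T'^{(i)})$, because $T'$ is minimizing and equals $T'^{(i)}$ near the support of $f_i^2$. For the first term, work in each component of $U$, where we may assume $m\geqslant0$ after reversing the orientation. Use the coarea formula, and apply \eqref{quasi} to the sets $\{m\one_{E_i}+f_i^1\geqslant l\}$ for $1\leqslant l\leqslant m$. This shows that the first term is at least $\bM(T'^{(i)})-o(1)\mu_i$. Hence $\bM(T_i)\geqslant\bM(T'^{(i)})-o(1)\mu_i$. Together with \eqref{gain} this forces $\mu_i=0$ for large $i$, which proves the claim.

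\smallskip
\emph{Step 3: A smooth weight.} Fix such a large $i$, and put $\mathcal{U}_s=\{\dist(\cdot,\Sigma_i)<s\tilde r_i\}$. Let $\pi$ be the nearest point projection to $\hat\Sigma_i$, and let $j$ be its $n$-dimensional Jacobian. On $\mathcal{U}_{2\theta}$ the function $j$ is smooth, with $|j-1|\leqslant C\theta$ and $|\nabla j|\leqslant C/\tilde r_i$, and $j=1$ on $\hat\Sigma_i$.

Push points toward $\hat\Sigma_i$ along normal geodesics by at most $\theta\tilde r_i$, and cut off this displacement at distance $c\tilde r_i$ from $\Sigma_i$. This gives a map $\Pi:N\to N$ which equals $\pi$ on $\mathcal{U}_\theta$, has Lipschitz constant at most $1+C\theta$, and is homotopic to the identity relative to $\Gamma$.

Choose smooth functions $\chi_1,\chi_2:N\to[0,1]$ with gradients at most $C/(\theta\tilde r_i)$, as follows. The function $\chi_1$ equals $1$ on $\mathcal{U}_\theta$ and is supported in $\mathcal{U}_{2\theta}$. The function $\chi_2$ vanishes exactly on $\Sigma_i$ and equals $1$ outside $\mathcal{U}_\theta$. Put
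\[\Psi=1+\chi_1(j-1)+C_2\theta\chi_2.\]
On $\mathcal{U}_\theta$ we have $\Psi\geqslant j$, with equality only on $\Sigma_i$. Outside $\mathcal{U}_\theta$ we have $\Psi>(1+\theta)(\operatorname{Lip}\Pi)^n$, if the constant $C_2$ is large. So every competitor $T'$ satisfies
\[\int\Psi\dif\Vert T'\Vert\geqslant\bM_i(\Pi_\#T')\geqslant\bM_i(T_i)=\int\Psi\dif\Vert T_i\Vert,\]
and the first inequality is strict unless $\spt T'\subset\Sigma_i$. The left side is the mass of $T'$ in the metric $\Psi^{2/n}g$. Hence every minimizer for this metric is supported in the smooth hypersurface $\Sigma_i$.

Finally, $|\Psi-1|\leqslant C\theta$, and $|\nabla\Psi|\leqslant C\tilde r_i^{-1}\one_{\mathcal{U}_{2\theta}}$. The set $\mathcal{U}_{2\theta}$ fills a fraction at most $C\theta$ of each ball of radius $c\tilde r_i$. By Lemma \ref{scale}(2) with $\gamma<8-p$,
\[\int_N|\nabla\Psi|^p\leqslant C\theta\Big(1+\int_{W''}\tilde r_i^{-p}\Big)\leqslant C\theta.\]
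Divide $\Psi$ by its constant value outside $\mathcal{U}_{2\theta}$, and take $\theta$ small.
\end{proof}

\appendix
\section{Appendix}
We state the known results used above. The first is the Minkowski estimate for a single minimizer.
\begin{thm}[\cite{CN}]\label{CNthm}
Let $E$ minimize perimeter in $B_2\subset\R^{n+1}$ and let $\gamma>0$. For $0<s\leqslant1$, the set $\sing E\cap\bar B_1$ is covered by $C(n,\gamma)s^{7-n-\gamma}$ balls of radius $s$.
\end{thm}

The second is the Meyers-Ziemer inequality. On a manifold it follows from the Euclidean case by a partition of unity and the isoperimetric inequality.
\begin{thm}[\cite{MZ}]\label{MZ}
Let $N$ be $\R^{n+1}$ or a closed connected Riemannian $(n+1)$-manifold. If $\kappa\geqslant0$ and $\int_{B_s}\kappa\leqslant\lambda s^n$ for all balls, then $\int_A\kappa\leqslant C(N)\lambda\Per(A)$ for every bounded set $A$ with $|A|\leqslant|N|/2$.
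\end{thm}

The last combines boundary regularity \cite{HSa}, the decomposition of codimension one currents into boundaries \cite[\S37]{Sim}, connectedness of the regular part \cite{BG} and the strict maximum principle \cite{Simb}.
\begin{thm}\label{structure}
Let $T$ be a minimizer for one of the problems in Theorem \ref{1}, with $\Gamma=\emptyset$ in the homological case. Near $\Gamma$, the set $\spt T$ is a smooth embedded hypersurface whose boundary is contained in $\Gamma$. Each component of $\spt T\setminus\Gamma$ has connected regular part, and has a neighborhood in which $T$ is an integer multiple of the boundary of a perimeter minimizing set. The regular part of a minimizing boundary in $\R^{n+1}$ is connected.
\end{thm}

\end{document}
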